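\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\on}{\operatorname}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Gr}{\on{Gr}}
\newcommand{\Cone}{\on{Cone}}
\newcommand{\Fun}{\on{Func}}
\newcommand{\CO}{\on{CO}}
\newcommand{\GFuk}{\on{Fuk}^{\#}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Resolutions of the diagonal]
{Resolutions of the diagonal for Fukaya categories of Fano zero loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
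We show that the diagonal of any Fano complete intersection in projective space, and more generally of any Fano zero locus of a tautological bundle on a product of Grassmannians, is split-generated by products of generalized Lagrangian branes. We deduce that the extended Fukaya categories of these manifolds are smooth and proper, that their Hochschild cohomology is quantum cohomology, and that the functors between them are split-generated by Lagrangian correspondences.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A theorem of Orlov \cite{orlov}, in the form given to it by To\"en \cite{toen}, says that the dg functors between derived categories of smooth projective varieties are exactly the Mukai functors, and that natural transformations are morphisms of kernels. Mirror symmetry predicts the same for Fukaya categories, with Lagrangian correspondences as kernels. Applied to the diagonal, this becomes the conjecture of Kontsevich \cite{kon} that the Hochschild cohomology of the Fukaya category is the quantum cohomology ring. For monotone manifolds, Ma'u, Wehrheim and Woodward \cite{mww} constructed the functor that turns kernels into functors. It acts on an extended Fukaya category, whose objects are sequences of correspondences. Whether it is an equivalence is an existence problem: the manifold must have enough branes to account for all of its quantum cohomology.

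In this paper we solve the problem for Fano complete intersections and for Fano zero loci in Grassmannians. Abouzaid and Smith \cite{as} showed how to approach such questions by building the diagonal out of product Lagrangians, and carried this out for tori. Among Fano manifolds, generators for the Fukaya category or for some of its summands have been found for intersections of two quadrics by Smith \cite{smith}, for hypersurfaces by Sheridan \cite{sher}, for toric varieties by Evans and Lekili \cite{el}, and for certain Grassmannians \cite{nu,el,cas}. The general criteria of \cite{abgen,gan,afooo} decide whether a given collection of Lagrangians generates, but do not produce one. Our generators are produced by correspondences, starting from cocores of affine varieties and from Clifford tori. We never need to compute their Floer cohomology.

\subsection{Summary of results}

We work over $\C$ with $\Z_2$-gradings. The manifolds we consider are the following.

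\begin{definition} \label{fzl} {\rm (Fano zero loci)}
Let $\Gr=\prod_{i=1}^r\Gr(k_i,n_i)$ with $0<k_i<n_i$, and let $S_i$ be the tautological subbundles. Let $E$ be a direct sum of tensor products of Schur functors of the $S_i^\vee$, such that
$$\det E=\cO(d_1,\ldots,d_r),\qquad d_i<n_i\ \text{ for all } i.$$
A \emph{Fano zero locus} is a connected component $X$ of the zero set of a transverse holomorphic section of $E$. We give $X$ the K\"ahler form of class $c_1(X)$ restricted from an invariant form on $\Gr$, and any $B$-field restricted from $\Gr$, for instance the trivial one.
\end{definition}

This class contains
\begin{enumerate}
\item all smooth Fano complete intersections in projective space, and all smooth complete intersections of total degree less than $n$ in $\Gr(k,n)$;
\item the orthogonal and symplectic Grassmannians;
\item fourteen of the seventeen families of Fano threefolds of Picard rank one, including those of index one and genus $3,\ldots,10,12$ (see the models in \cite{ccgk});
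\item the moduli spaces of stable bundles of rank two and fixed odd determinant on curves of genus at least two, up to symplectomorphism \cite{dr}. These are the manifolds of the rank two Floer field theory \cite{wwfield}.
\end{enumerate}

Write $\GFuk(X_0,X_1)_w$ for the $A_\infty$ category of generalized Lagrangian correspondences from $X_0$ to $X_1$ with disk invariant $w$, and put $\GFuk(X)_w=\GFuk(\on{pt},X)_w$. The definitions are in Section \ref{extended}. A \emph{product} is a sequence $(K^t,K')$ that passes through the point, where $K,K'$ are generalized branes and $t$ denotes transpose. The main result is:

\begin{theorem} \label{main} {\rm (Resolution of the diagonal)}
Let $X$ be a Fano zero locus. Then the diagonal $\Delta$ is split-generated in $\GFuk(X,X)_0$ by finitely many products.
\end{theorem}

It has the following consequences for the functor of \cite{mww},
\begin{equation} \label{phi}
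\Phi:\GFuk(X_0,X)_v\to\prod_w\Fun\bigl(\GFuk(X_0)_w,\GFuk(X)_{w+v}\bigr).
\end{equation}

\begin{theorem} \label{functors} {\rm (Hochschild cohomology and representability)}
Let $X$ be a Fano zero locus.
\begin{enumerate}
\item The categories $\GFuk(X)_w$ are smooth and proper. Together they are split-generated by finitely many objects.
\item The functor $\Phi$ induces an isomorphism of rings
$$QH^*(X)\cong\bigoplus_w HH^*(\GFuk(X)_w).$$
\item For every closed monotone $X_0$, the functor \eqref{phi} is cohomologically full and faithful. If $X_0$ is also a Fano zero locus, then $\Phi$ becomes an equivalence once all the Fukaya categories in \eqref{phi} are replaced by their split-closed triangulated envelopes.
\end{enumerate}
\end{theorem}

Both theorems concern the extended category, in which we allow $B$-fields and Liouville factors on the intermediate manifolds. We do not show that embedded monotone Lagrangians suffice, and we do not identify the categories with their mirrors. The work of Fukaya \cite{fuk} suggests that our generators are represented by immersed Lagrangians with bounding cochains, but we do not prove this.

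The proof moves the diagonal into simpler manifolds, one local factor of quantum cohomology at a time. Suppose that $X$ is cut out by divisors $D_1,\ldots,D_c$ in a product $M$ of projective spaces. A torus bundle $C$ linking these divisors is a monotone correspondence from $X$ to $M$. We give each intersection of a curve with $D_j$ a weight $\zeta_j\in\C$. The composite $(C,C^t)$ then contains a Koszul complex on $\Delta$, whose maps are the classes $[D_j]\mp\zeta_j$ up to constants. For each local factor there is a choice of $\zeta$ that makes all these maps nilpotent, and for that choice $(C,C^t)$ split-generates the factor (Theorem \ref{koszul}). Setting $\zeta_j=0$ amounts to deleting $D_j$. The quantum relations of $M$ force what remains to be the product of an affine variety and projective spaces, and resolutions of the diagonal are known for both. A second correspondence, with flag manifolds as fibers, reduces zero loci in Grassmannians to this case.

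Several of these ideas come from earlier work. Floer--Euler classes of sphere bundles appear in Perutz \cite{per}, Biran--Khanevsky \cite{bk} and Wehrheim--Woodward \cite{wwtri}. Generation by cones of nilpotent maps is due to Seidel \cite{seidel}. Evans and Lekili \cite{el} used it for Koszul complexes on the diagonal that arise from group actions. The second correspondence is the one used by Martin \cite{martin} to compare abelian and nonabelian quotients. The division into zero and nonzero weights follows Witten's Higgs and Coulomb vacua \cite{witten}.

Section \ref{extended} lists the Floer theory that we quote. Section \ref{fibered} treats fibered correspondences in general, Section \ref{ci} treats complete intersections, and Section \ref{proofs} proves the two theorems. Our conventions and two algebraic lemmas are in Section \ref{conv}.

\section{Extended Fukaya categories} \label{extended}

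In this section we fix the setting and state the results from the literature that are used later.

\subsection{Generalized branes}

\begin{definition} \label{branes} {\rm (Backgrounds and branes)}
\begin{enumerate}
\item A \emph{background} is a product $Y=Y'\times F$ of a spin Liouville manifold $Y'$ of finite type and a closed symplectic manifold $F$. It carries a Hermitian connection on $\det TY$ with Chern form $\omega$, a background class in $H^2(Y;\Z_2)$, and a \emph{$B$-field}, that is, a two-cocycle with values in $\C^*$. The last two are pulled back from $F$, up to coboundary. The background is \emph{closed} if $Y'$ is a point.
\item A \emph{brane} is an oriented Lagrangian $L\subset Y$ with a relative spin structure and a trivialization of the $B$-field. It must be \emph{balanced}: the section of $\det TY|_L$ given by the orientation is homotopic to a parallel one. A noncompact brane must be a product of a compact Lagrangian with exact Lagrangians that are conical at infinity.
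\item For $\beta\in H_2(Y,L)$ of Maslov index two, let $n_\beta\in\C$ count the holomorphic disks of class $\beta$ through a generic point of $L$, weighted by the $B$-field. The \emph{disk invariant} is $w(L)=\sum n_\beta$.
\item A \emph{generalized correspondence} between closed backgrounds $Y_0$ and $Y_k$ is a sequence of branes $L_j\subset Y_{j-1}^-\times Y_j$ in which each noncompact $Y_j$ is adjacent to at least one compact brane. Its disk invariant is $\sum w(L_j)$. A \emph{generalized brane} is a generalized correspondence starting from the point.
\end{enumerate}
\end{definition}

A simply connected Lagrangian is balanced. In a simply connected background, $L$ is balanced if and only if area equals half the Maslov index on $H_2(Y,L)$. Counts of pseudoholomorphic quilts, weighted by the $B$-fields and oriented as in \cite{wwor}, define the categories $\GFuk(X_0,X_1)_w$.

\begin{remark} \label{setting} {\rm (Comparison with \cite{mww})}
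Our setting is wider than that of \cite{mww} in three ways, and none of them requires new analysis.
\begin{enumerate}
\item The balanced condition replaces a torsion assumption on fundamental groups. Both serve to make the energy of a quilt a function of its index and limits; see \cite{wwquilt}. The weights from $B$-fields are locally constant and multiplicative under gluing, so they preserve every identity obtained by counting boundary points.
\item Disk invariants need not vanish. As in \cite[Section 4.4]{mww} and \cite[Section 2]{sher}, disk bubbles of index two affect only the square of the differential, to which they contribute the difference of the disk invariants.
\item A patch may map to a noncompact manifold. Such a patch has bounded energy and a boundary component on a compact brane, so bounded geometry confines it to a compact set. Functors from wrapped categories along compact correspondences are constructed in \cite[Section 5]{el}.
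\end{enumerate}
\end{remark}

\subsection{Quoted results}

We use the following results in the setting just described.

\begin{enumerate}
\item[(P1)] (Categorification, \cite[Theorem 1.1 and Section 5.3]{mww}.) Concatenation extends to the $A_\infty$ functor \eqref{phi}, and $\Phi(\Delta)$ is isomorphic to the identity.

\item[(P2)] (Functoriality in one entry.) Inserting a generalized correspondence at a fixed place in a fixed sequence is an $A_\infty$ functor. So is inserting $N_1\times N_2$, as a function of either factor. These are the functors of (P1) for the remaining entries, after folding. If $N_1$ ranges over exact Lagrangians in $(Y')^-\times Y'$ and the two neighboring entries are compact, the functor is defined on the wrapped Fukaya category \cite[Section 5]{el}. Inserting a diagonal does not change the isomorphism class of a sequence.

\item[(P3)] (Products, \cite[Section 7]{as}.) On the summand with $w=w(K)$, the bimodule of $\Phi(K^t,K')$ is the Yoneda bimodule $\Hom(K,\cdot)\otimes\Hom(\cdot,K')$. On the other summands it is acyclic. The functor $\Phi$ is cohomologically full and faithful on products. This is the K\"unneth formula for quilts with a patch labelled by the point, combined with the Yoneda lemma.

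\item[(P4)] (Quantum cohomology, \cite{wwfun}, \cite[Section 2]{sher}.) We have $HF(\Delta,\Delta)\cong QH^*(X)$. An interior marked point makes each class of $QH^*(X)$ into a Hochschild cocycle of $\GFuk(X,X)_0$. For a compact brane $C\subset X^-\times Y$, the ring $HF(C,C)$ acts on $(C,C^t)$ by (P2), and
$$HF(\Delta,(C,C^t))\cong HF(C,C)$$
as modules. The action of $QH^*(X)$ on $(C,C^t)$ factors through the unital ring homomorphism $\CO:QH^*(X^-\times Y)\to HF(C,C)$.

\item[(P5)] (Duality, \cite{wwfun}, \cite[Section 2]{sher}.) There is a trace on $HF(\Delta,\Delta)$ for which composition gives a perfect pairing between $HF(Q,\Delta)$ and $HF(\Delta,Q)$, for every object $Q$. By the five lemma this extends to twisted complexes $Q$.

\item[(P6)] (Divisor formula, \cite[Section 6]{aur}, \cite[Section 2]{sher}.) Let $L\subset Y$ be a compact brane, and let $\hat a\in H^2(Y,L;\C)$ have image $a\in H^2(Y;\C)$. Then
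$$\CO(a)=\alpha(\hat a)\cdot1,\qquad\text{where}\quad\alpha(\hat a):=\sum_\beta n_\beta\langle\hat a,\beta\rangle.$$
If $\hat a$ is the coboundary of $x\in H^1(L;\C)$, then the Floer differential of $x$ is $\pm\alpha(\hat a)\cdot1$.

\item[(P7)] (Cocores, \cite{cdgg,gps}.) If $Y'$ is Weinstein, then in the wrapped Fukaya category of $(Y')^-\times Y'$ the diagonal is generated by the products of cocores of $Y'$.
\end{enumerate}

\subsection{The classical limit} \label{classical}

\begin{definition} {\rm (Fibered correspondences)}
Let $X$ be a closed simply connected background. A compact brane $C\subset X^-\times Y$ is \emph{fibered} if $C\to Y$ is an embedding and $\pi:C\to X$ is a fiber bundle with connected fibers. We write $c$ for the dimension of the fiber, and
$$A=(C,C^t)\in\GFuk(X,X)_0.$$
\end{definition}

The intersections that define $\Hom(\Delta,\Delta)$, $\Hom(\Delta,A)$, $\Hom(A,\Delta)$ and $\Hom(A,A)$ are clean and connected. They are $X$, $C$, $C$ and $C\times_XC$. We compute with Morse functions on these manifolds and small perturbations. The area of a quilt with such corners is half its Maslov index, and is a nonnegative integer. (Only operations with a bounded number of inputs are used below, so the perturbations can be made small for all of them at once.)

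Weight each quilt by $q^{\rm area}$, where $\deg q=2$. The four complexes, and $CF(C,C)$, become finitely generated free $\Z$-graded $\C[q]$-modules. The structures in (P4)--(P6) are defined over $\C[q]$, with $q\alpha$ in place of $\alpha$. Setting $q=1$ recovers the original theory. Modulo $q$ only quilts of area zero remain. They compute Floer theory in a neighborhood of the clean intersection, which is described by Po\'zniak \cite{poz} and, at chain level, by Abouzaid \cite{abplumb}:

\begin{enumerate}
\item[(P8)] (Classical limit.) Modulo $q$, the algebra $\Hom(\Delta,\Delta)$ and its module $\Hom(\Delta,A)$ are quasi-isomorphic to the de Rham algebra $\Omega(X)$ and its module $\Omega(C)$. The map $\CO$ becomes restriction, and $H^*(C)$ acts on $H^*(C)$ by the cup product. The complex $\Hom(A,\Delta)$ has cohomology $H^{*+c}(C)$, and the pairing in (P5) is the Poincar\'e pairing of $C$.
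\end{enumerate}

In each of these complexes, a class of lowest degree in the cohomology modulo $q$ lifts to $\C[q]$. This follows from the long exact sequence for multiplication by $q$. In particular $1\in H^0(C)$ gives morphisms
$$u\in H^0\Hom(\Delta,A),\qquad v\in H^{-c}\Hom(A,\Delta).$$

\section{Fibered correspondences and the diagonal} \label{fibered}

In this section we give two conditions under which $A=(C,C^t)$ split-generates the diagonal, or a summand of it.

\subsection{Homologically essential fibers}

\begin{proposition} \label{essential} {\rm (Splitting off the diagonal)}
Let $C\subset X^-\times Y$ be fibered, with $Y$ closed. Suppose that some class $b\in H^c(Y)$ has nonzero integral over the fiber. Then $\Delta$ is a direct summand of a shift of $A$.
\end{proposition}

\begin{proof}
We work over $\C[q]$. The composite $v\circ\CO(b)\circ u$ lies in $H^0\Hom(\Delta,\Delta)=\C$, so it can be computed modulo $q$. By (P8), the trace of its product with the point class is
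$$\pm\int_Cb\cup\pi^*[\on{pt}]\neq0.$$
The composite is therefore a nonzero multiple of the identity.
\end{proof}

\subsection{Torus fibers}

Suppose now that $\pi:C\to X$ is a principal $T^c$-bundle, with associated line bundles $L_1,\ldots,L_c$. We use the same letter for a line bundle and its first Chern class. The pullback of $L_j$ to $X\times Y$ is trivialized along $C$, and so has a relative Chern class
$$\hat L_j\in H^2(X\times Y,C).$$

\begin{theorem} \label{koszul} {\rm (Generation by torus bundles)}
Let $C$ be a fibered correspondence which is a principal torus bundle over $X$. Let $e\in QH^*(X)$ be a nonzero idempotent such that $(L_j-\alpha(\hat L_j))e$ is nilpotent for $j=1,\ldots,c$. Then $A$ split-generates $e\Delta$, and $HF(C,C)\neq0$.
\end{theorem}

\begin{proof}
Choose a basis $\hat\ell_1,\ldots,\hat\ell_c$ for the formal complex linear combinations of the $\hat L_j$, such that the images $\ell_1,\ldots,\ell_s$ in $H^2(X;\C)$ are linearly independent and $\ell_j=0$ for $j>s$. The elements $(\ell_j-\alpha(\hat\ell_j))e$ are again nilpotent. In particular $\alpha(\hat\ell_j)=0$ for $j>s$. Connection forms give a quasi-isomorphism
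\begin{equation} \label{model}
\Omega(C)\simeq N\otimes\Lambda(x_{s+1},\ldots,x_c),\qquad N=\Omega(X)\otimes\Lambda(x_1,\ldots,x_s).
\end{equation}
Here $dx_j$ represents $\ell_j$ for $j\le s$. For $j>s$ the form $x_j$ is closed, and its coboundary is $\pm\hat\ell_j$.

We first construct a map from a Koszul complex to $A$, working over $\C[q]$. For $j\le s$ let
$$\eps_j=\ell_j-q\,\alpha(\hat\ell_j).$$
By (P4) this is a natural endomorphism of degree two of all twisted complexes on $\Delta$ and $A$. By (P4) and (P6) it acts as zero on $A$. Define
$$K_0=\Delta,\qquad K_j=\Cone\bigl(\eps_j:K_{j-1}[-2]\to K_{j-1}\bigr).$$
Start with $u_0=u$. Given $u_{j-1}:K_{j-1}\to A$, naturality shows that
$$u_{j-1}\circ\eps_j=\eps_j\circ u_{j-1}=0,$$
so $u_{j-1}$ extends to $u_j:K_j\to A$. For $j>s$, the class $x_j$ is a Floer cocycle by (P6), and so defines an endomorphism of $A$ of degree one. For $I\subset\{s+1,\ldots,c\}$ let $x_I$ be the ordered product of the corresponding endomorphisms. The maps $x_I\circ u_s$ assemble to
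$$g:K:=\bigoplus_IK_s[-|I|]\to A.$$

We claim that $g$ induces a quasi-isomorphism on $\Hom(\Delta,\cdot)$. Since the complexes are graded, free and finitely generated, it is enough to check this modulo $q$. Let $R$ be a minimal model of $\Omega(X)$. Then $R^0=\C$ and $R^1=0$. Over $R$, both $N$ and $K_s$ are of Koszul type for $\ell_1,\ldots,\ell_s$, in the sense of Definition \ref{ktype}. For $N$ this is clear from \eqref{model}. For $K_s$ it follows by induction: a Hochschild cocycle acts on a twisted complex by its length zero term along the diagonal, plus terms that contain the differential at least once, and the latter lower the exterior degree.

Compose $u_s$ with the projection of \eqref{model} onto $N$. The result takes $1$ to $1$, so it is a quasi-isomorphism by Lemma \ref{rigid}. By (P8), the map induced by $g$ on cohomology modulo $q$ is a map of free modules over $\Lambda(x_{s+1},\ldots,x_c)$. We have just seen that it is an isomorphism modulo the augmentation ideal. That ideal is nilpotent, so the map is an isomorphism, which proves the claim.

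Now set $q=1$ and let $Q=\Cone(g)$. The claim says that $HF(\Delta,Q)=0$. By (P5) we get $HF(Q,\Delta)=0$, and hence $HF(Q,K)=0$. The triangle $K\to A\to Q\to K[1]$ therefore splits. Thus $K_s$ is a direct summand of $A$.

The idempotent $e$ acts naturally, so $eK_j$ is the cone of $\eps_j$ on $eK_{j-1}$. This endomorphism is nilpotent by hypothesis. By Lemma \ref{nilp}, $eK_j$ split-generates $eK_{j-1}$. Descending from $j=s$, we see that $eK_s$, and hence $A$, split-generates $e\Delta$. Finally, $K_s$ is a nonzero twisted complex on $\Delta$, so $HF(\Delta,K_s)\ne0$. This group is a summand of $HF(\Delta,A)\cong HF(C,C)$.
\end{proof}

\section{Correspondences for complete intersections} \label{ci}

In this section we prove Theorem \ref{main} when all $k_i=1$. We regard each factor $\P^{n_i-1}$ as a hyperplane in $\P^{n_i}$, and put
$$M=\prod_{i=1}^r\P^{n_i},$$
with hyperplane classes $H_i$. Then $X$ is a component of a transverse intersection of divisors $D_j=\{f_j=0\}$, $j=1,\ldots,c$. Here $f_j$ is a section of
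$$L_j=\cO(d_{j1},\ldots,d_{jr}),\qquad d_{ji}\ge0.$$
We list the added hyperplanes first, so that $L_i=H_i$ for $i\le r$. The class
$$\kappa=c_1(M)-\sum_jL_j=\sum_i(n_i-d_i)H_i$$
is ample and restricts to $c_1(X)$. Being Fano, $X$ is simply connected.

\subsection{The linking torus bundle}

The torus bundle must be large enough to be monotone. We obtain it by deformation to the normal cone.

Fix $b>1$ so close to $1$ that $c_1(M)-b\sum L_j$ is ample, and let $\omega_0$ be the invariant K\"ahler form in this class. Give $L_j$ its invariant metric, with Chern form $\theta_j\ge0$. Let $p:P\to M$ be the fiber product of the bundles $\P(L_j\oplus\cO)$, with fiber coordinates $y_j\in L_j\cup\{\infty\}$. We normalize $dd^c$ so that $dd^c\log(1+|y|^2)$ has area one on $\P^1$. Then
$$\Omega=\omega_0+b\sum_j\bigl(\theta_j+dd^c\log(1+|y_j|^2)\bigr)$$
is a K\"ahler form on $P$. Indeed, each term of the sum is the pullback of a Fubini--Study form and is positive in the direction of $y_j$.

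Put $\rho=(b-1)^{-1/2}$. The disk $|y_j|\le\rho$ in a fiber has area one. On the torus bundle
$$Z=\{(x,y):x\in X,\ |y_j|=\rho\text{ for all }j\}$$
the form $\Omega$ restricts to the pullback of $\omega_0+(b-1)\sum\theta_j$. This is the invariant form of class $\kappa$, which is the symplectic form of $X$.

For $t>0$ let $M_t\subset P$ be the graph $\{ty_j=f_j(x)\}$. The projection $p$ identifies it with $M$, and identifies $\Omega|_{M_t}$ with a K\"ahler form $\omega_t$ of class $c_1(M)$. Since the $df_j$ are independent along $X$, the family $M_t$ extends smoothly to $t=0$ near the polydisk bundle $\{x\in X,\ |y_j|\le\rho\}$. There its central fiber is $P|_X$. For small $t$, symplectic parallel transport gives an embedding $\iota_t$ of the polydisk bundle into $M_t$. We obtain a Lagrangian
$$C_t=\{(p(z),\iota_t(z)):z\in Z\}\subset X^-\times(M,\omega_t).$$
It is a principal $T^c$-bundle over $X$ with line bundles $L_j$, and it is disjoint from each $X\times D_j$.

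The two maps $C_t\to M$, one through each factor, are close and so canonically homotopic. Hence for $\beta\in H_2(X\times M,C_t)$, the projection of $\beta$ to $M$ minus its projection to $X$ defines a class $\deg\beta\in H_2(M)$. Let $m_j(\beta)$ be the intersection number of $\beta$ with $X\times D_j$.

\begin{lemma} \label{area} {\rm (Area and index)}
For every $\beta\in H_2(X\times M,C_t)$,
$$\omega(\beta)=\tfrac12\mu(\beta)=\kappa\cdot\deg\beta+\sum_jm_j(\beta),
\qquad\langle\hat L_j,\beta\rangle=m_j(\beta)-L_j\cdot\deg\beta.$$
\end{lemma}

\begin{proof}
The fiber circles generate $H_1(C_t)$. So the relative group is generated by $H_2(M)$, $H_2(X)$, and the transported fiber disks $\beta_1,\ldots,\beta_c$. For $\beta\in H_2(M)$ we have $\deg\beta=\beta$ and $m_j=L_j\cdot\beta$. For $\beta\in H_2(X)$ we have $\deg\beta=-\beta$ and $m_j=0$. The disk $\beta_k$ has area one, Maslov index two, degree zero, and $m_j=\langle\hat L_j,\beta_k\rangle=\delta_{jk}$. The formulas hold in each case.
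\end{proof}

Thus $C_t$ is balanced. Its tangent bundle is the sum of $\pi^*TX$ and a trivial bundle, so it is oriented, and it is relatively spin for a suitable background class on $M$. The $B$-field of $X$ is the restriction of a $B$-field $B$ on $M$. Using $B$ on $M$ and the canonical homotopy, $C_t$ becomes a brane for which a disk of class $\beta$ has weight $B(\deg\beta)$.

\subsection{Disks of index two}

\begin{lemma} \label{disks} {\rm (Classification of disks)}
Let $t$ be sufficiently small. If $n_\beta\ne0$, then either all $m_j(\beta)$ vanish, or $\beta$ is one of the fiber classes $\beta_j$. Moreover $n_{\beta_j}=\pm1$.
\end{lemma}

\begin{proof}
By monotonicity the numbers $n_\beta$ do not depend on the almost complex structure. We examine the integrable one, conjugated on the factor $X^-$. A sphere of Chern number one lies in the factor $X$ and has all $m_j=0$, so we need only consider smooth disks.

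Take a sequence of holomorphic disks of index two with boundary on $C_t$, where $t\to0$. They have area one in the fixed K\"ahler manifold $X^-\times P$. Near the boundary, the pairs $(X^-\times M_t,C_t)$ converge smoothly. A subsequence therefore converges to a stable disk with boundary on $C_0$. At every point of its image, and for every $j$, either $f_j(x)=0$ or $y_j=\infty$.

On a disk component of the limit, $y_j$ is finite along the boundary. So all $f_j$ vanish identically, and the component lies in $X^-\times P|_X$. Its projection to $X^-\times X$ has boundary on the diagonal, and so is the same as a holomorphic sphere in $X$. The sphere components also contribute effective classes to the degree. Hence $\deg\beta$ is effective for every holomorphic disk of index two, once $t$ is small.

We also have $m_j(\beta)\ge0$ by positivity of intersections. Since $\kappa$ is ample and integral, the equation
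$$\kappa\cdot\deg\beta+\sum_jm_j(\beta)=1$$
leaves two cases. Either all $m_j$ vanish, or $\deg\beta=0$ and exactly one $m_j$ is nonzero and equal to one.

In the second case the limit projects to a point of $X\times M$, so it lies in a fiber $(\P^1)^c$. It has no sphere components, because these have area at least $b>1$. It has intersection number zero with the divisors $y_k=\infty$, which the $M_t$ do not meet, and so it avoids them. Its components are therefore given by Blaschke products, of total degree one in $y_j$ and zero in the other coordinates. Thus the limit is a standard fiber disk.

These disks lie in the region where the family is smooth. They are regular, because their Riemann--Hilbert problem is an extension of a trivial one by one with partial indices $2,0,\ldots,0$. Exactly one of them passes through each point of $C_0$. By the implicit function theorem the same holds for $C_t$, and $n_{\beta_j}=\pm1$.
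\end{proof}

We fix such a $t$, and write $C=C_t$ and $\nu_j=n_{\beta_j}$.

\subsection{Weights along the divisors}

For $\zeta\in(\C^*)^c$, multiply the weight of each curve by $\prod\zeta_j^{m_j}$, where $m_j$ is its intersection number with $D_j$. This is a change of the $B$-field on $M$, and $C$ remains a brane. By Lemmas \ref{area} and \ref{disks},
\begin{equation} \label{alpha}
\alpha(\hat L_j)=\nu_j\zeta_j-L_j\cdot a,\qquad\alpha([X\times D_j])=\nu_j\zeta_j.
\end{equation}
Here $a=\sum n_\beta\deg\beta\in H_2(M;\C)$, summed over the classes with all $m_j=0$. It does not depend on $\zeta$.

We also need to let some $\zeta_j$ vanish. Choose perturbation data on $M$ that agree near $\bigcup D_j$ with the integrable complex structure and the zero Hamiltonian. This does not obstruct transversality, since each patch in $M$ has boundary on $C$, and all spheres in $M$ are regular for the integrable structure. Every curve now has $m_j\ge0$, by positivity of intersections and because $L_j$ is nef. The operations and homotopies that involve only $\Delta$, $A$ and $C$ are therefore polynomial in $\zeta$, and modulo $q$ they do not depend on $\zeta$. So (P4)--(P6) and (P8), and with them Theorem \ref{koszul}, hold for these objects at every $\zeta\in\C^c$.

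Let $e\in QH^*(X)$ be a primitive idempotent, and let $\lambda_j$ be the unique eigenvalue of $L_j$ on $eQH^*(X)$. We choose
\begin{equation} \label{zeta}
\zeta_j=\nu_j(\lambda_j+L_j\cdot a),
\end{equation}
so that $\alpha(\hat L_j)=\lambda_j$. The hypothesis of Theorem \ref{koszul} is then satisfied.

\begin{lemma} \label{closed} {\rm (Vanishing weights)}
For the weights \eqref{zeta}, if $\zeta_j=0$ and $d_{ji}>0$, then $\zeta_i=0$.
\end{lemma}

\begin{proof}
A line in the $i$-th factor of $M$ has intersection number $d_{ji}$ with $D_j$. So the weighted quantum cohomology of $M$ has the relation $H_i^{n_i+1}=q_i\prod_j\zeta_j^{d_{ji}}$, for some $q_i\in\C^*$. By (P6) and \eqref{alpha}, the map $\CO$ sends the class $H_i$ of $M$ to the scalar $\nu_i\zeta_i$. The ring $HF(C,C)$ is nonzero by Theorem \ref{koszul}. Hence
\begin{equation} \label{relation}
(\nu_i\zeta_i)^{n_i+1}=q_i\prod_j\zeta_j^{d_{ji}},
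\end{equation}
and the lemma follows.
\end{proof}

\begin{example} {\rm (Hypersurfaces)}
Let $X\subset\P^{n-1}$ have degree $d\le n-2$, with trivial $B$-field. No class has $\kappa\cdot\deg\beta=1$, so $a=0$. If $\lambda$ is an eigenvalue of the hyperplane class, then $\zeta=(\pm\lambda,\pm d\lambda)$. Equation \eqref{relation} says that $\lambda=0$ or $\lambda^{n-d}=\pm d^d$, in agreement with Givental \cite{giv}.
\end{example}

\subsection{The complement}

Keep the weights \eqref{zeta}, and put
$$J=\{j:\zeta_j=0\},\qquad I=\{i:d_{ji}>0\text{ for some }j\in J\},\qquad Y=M\setminus\bigcup_{j\in J}D_j.$$
The equations $f_j$ with $j\in J$ involve only the factors indexed by $I$. By Lemma \ref{closed}, they include a hyperplane in each of these factors. Hence $Y=Y'\times F$, where
$$Y'=\Bigl\{x\in\prod_{i\in I}\C^{n_i}:f_j(x)\ne0\text{ for }j\in J\Bigr\},\qquad F=\prod_{i\notin I}\P^{n_i}.$$

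\begin{lemma} \label{complement} {\rm (Passage to a Weinstein factor)}
There is a background $\hat Y'\times F$, with $\hat Y'$ Weinstein, and a fibered correspondence $C\subset X^-\times\hat Y'\times F$ such that $(C,C^t)$ split-generates $e\Delta$.
\end{lemma}

\begin{proof}
Let $\omega_F$ be the invariant form of class $c_1(F)$. On $Y$ we have $\omega_t=\omega_F+dd^c\phi$, where $\phi$ differs from $\sum_{i\in I}(n_i+1)\log(1+|x_i|^2)$ by a bounded function. The function
$$\psi=|x|^2+\sum_{j\in J}|f_j(x)|^{-2}-R$$
is exhausting and strictly plurisubharmonic on $Y'$, and $\psi-\phi$ tends to infinity at infinity. Take the constant $R$ so large that $\psi<\phi-1$ near the image of $C$. Let $\tilde\phi$ be a regularized maximum of $\phi$ and $\psi$. Then $\tilde\omega=\omega_F+dd^c\tilde\phi$ is K\"ahler. Since $\tilde\phi-\phi$ vanishes near $C$, the submanifold $C$ is still Lagrangian. It is still balanced if we correct the connection by $d^c(\tilde\phi-\phi)$.

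The difference $\tilde\phi-\psi$ has compact support. Moser's argument for the linear path of K\"ahler forms identifies $\tilde\omega$ with the product form $dd^c\psi+\omega_F$. The real algebraic function $\psi$ has finitely many critical values. Its large sublevel sets are therefore Stein domains, and we let $\hat Y'$ be the completion of one that is large enough to contain the projection of $C$.

Give $Y$ the $B$-field obtained from $B$ and the nonzero weights $\zeta_j$. This field and the background class are pulled back from $F$, since $H_i$ vanishes on $Y$ for $i\in I$. The complex structure of $Y$ is convex at infinity, so it may be used to compute the numbers $n_\beta$. The holomorphic disks in $X^-\times Y$ are exactly those in $X^-\times M$ with $m_j=0$ for all $j\in J$. Thus $\alpha(\hat L_j)$ is still given by \eqref{alpha}, and equals $\lambda_j$. Theorem \ref{koszul} now applies.
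\end{proof}

The factor $F$ is covered by \cite{el}. We include the short argument because we need arbitrary $B$-fields.

\begin{lemma} \label{clifford} {\rm (Projective spaces)}
Let $F$ be a product of projective spaces with any $B$-field. Then $\Delta_F$ is split-generated by finitely many products $T\times T$, where $T$ is the Clifford torus with a brane structure.
\end{lemma}

\begin{proof}
The ring $QH^*(F)=\bigotimes\C[H_i]/(H_i^{n_i+1}-q_i)$, with $q_i\ne0$, is semisimple. Let $e'$ be the idempotent on which each $H_i$ equals a given root $z_i$. Choose the brane structure on $T$ so that each of the $n_i+1$ basic disks in the $i$-th factor has weight $z_i$. Then $HF(T,T)\ne0$ by \cite{cho,aur}, and $\CO(H_i)=z_i$ by (P6). So $HF(e'\Delta_F,T\times T)\ne0$. By (P5), some composite $e'\Delta_F\to T\times T\to e'\Delta_F$ is nonzero. The endomorphism ring of $e'\Delta_F$ is $\C$, so $e'\Delta_F$ is a summand of a shift of $T\times T$.
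\end{proof}

\begin{proposition} \label{cicase} {\rm (Resolution for complete intersections)}
Theorem \ref{main} holds when all $k_i=1$.
\end{proposition}

\begin{proof}
Let $e$ be a primitive idempotent. By Lemma \ref{complement}, $e\Delta$ is split-generated by
$$(C,C^t)\cong(C,\ \Delta_{\hat Y'}\times\Delta_F,\ C^t).$$
Apply the functors of (P2), first to the resolution of $\Delta_{\hat Y'}$ in (P7), and then to the resolution of $\Delta_F$ in Lemma \ref{clifford}. This shows that $(C,C^t)$ is split-generated by the sequences
$$(C,\ (K\times T)^t,\ K'\times T,\ C^t),$$
where $K,K'$ are cocores of $\hat Y'$. Cocores are contractible, so they are branes. Each of these finitely many sequences is the product of the generalized branes $(K\times T,C^t)$ and $(K'\times T,C^t)$. Since $\Delta$ is the finite direct sum of the objects $e\Delta$, the proposition follows.
\end{proof}

\section{Zero loci and functors} \label{proofs}

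\subsection{From Grassmannians to projective spaces}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X$ be a component of the zero set of a transverse section $\sigma$ of $E$. Put
$$M'=\prod_i(\P^{n_i-1})^{k_i},$$
with hyperplane classes $H_{ia}$, and give it the invariant form of class $\sum_{i,a}(n_i-d_i)H_{ia}$. Let $M^\circ\subset M'$ be the open set on which the $k_i$ lines are linearly independent for every $i$. Taking spans gives a holomorphic submersion $M^\circ\to\Gr$. The complement of $M^\circ$ has codimension at least two, since $k_i<n_i$.

On $M^\circ$, each $S_i$ is the direct sum of the tautological lines. So the pullback of $E$ is a sum of line bundles $L_j$ of nonnegative multidegrees, with $\sum_jL_j=\sum_{i,a}d_iH_{ia}$. The pullback of $\sigma$ extends to a section $f$ of $\bigoplus L_j$ on $M'$, which is transverse on $M^\circ$.

Let $Z\subset M^\circ$ consist of the tuples of mutually orthogonal lines whose spans give a point of $X$. It is a bundle over $X$ with fiber $\prod_iU(k_i)/T^{k_i}$. The symplectic form restricts on $Z$ to the pullback of the form of $X$, because both are induced by the same form on the product of Stiefel manifolds.

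The zero set of $f$ may be singular outside $M^\circ$. By Bertini's theorem, for a generic section $g$ and all small $t\neq0$, the section $f+tg$ is transverse everywhere. The family of zero sets is smooth near the compact set $Z$. Parallel transport thus embeds $Z$ in a component $X'$ of the zero set of $f+tg$. The manifold $X'$ is a Fano zero locus in a product of projective spaces, and its symplectic form has class $c_1(X')$. With $c=\sum k_i(k_i-1)$ we have
$$\dim_\C X'=\dim_\C X+c,\qquad\dim_{\mathbb R}Z=2\dim_\C X+c.$$
So $Z$ defines a Lagrangian $C\subset X^-\times X'$.

This Lagrangian is simply connected, hence orientable and balanced. The classes $c_1(S_i^\vee)$ pull back to $\sum_aH_{ia}$ on $C$. The vertical tangent bundle is a sum of line bundles with Chern classes $H_{ia}-H_{ia'}$, $a<a'$. Hence $w_2(C)$ and the pullback of the $B$-field of $X$ are restrictions of classes on $M'$. For a suitable background class and $B$-field on $X'$, restricted from $M'$, we conclude that $C$ is a fibered correspondence.

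The class $\prod_i\prod_{a<a'}(H_{ia}-H_{ia'})$ restricts on the fiber to its Euler class, up to sign. Its integral is $\pm\prod k_i!\ne0$. By Proposition \ref{essential}, $\Delta_X$ is a summand of a shift of
$$(C,C^t)\cong(C,\Delta_{X'},C^t).$$
By Proposition \ref{cicase}, $\Delta_{X'}$ is split-generated by finitely many products $(K^t,K')$. By (P2), $\Delta_X$ is then split-generated by the products $(C,K^t,K',C^t)$.
\end{proof}

\subsection{Functors and Hochschild cohomology}

The remaining argument is formal, and follows \cite[Section 7]{as}.

\begin{proof}[Proof of Theorem \ref{functors}]
Let $(K_a^t,K_a')$ be finitely many products that split-generate $\Delta$. By (P1) and (P3), the diagonal bimodule of $\GFuk(X)_w$ is split-generated by the Yoneda bimodules of those pairs $K_a,K_a'$ with disk invariant $w$. This is smoothness. Tensoring with the Yoneda module of any object shows that the $K_a'$ split-generate. All Floer complexes are finite-dimensional, so the categories are proper. This proves (1).

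Let $L$ be an object of $\GFuk(X_0,X)_v$. By (P2), $L\cong(L,\Delta)$ is split-generated by the sequences $(L,K_a^t,K_a')$, which are products. So products split-generate $\GFuk(X_0,X)_v$. An $A_\infty$ functor that is cohomologically full and faithful on a collection of objects remains so on everything they split-generate. Thus (P3) gives the first statement of (3). Taking $X_0=X$ and considering the endomorphisms of $\Delta$, we obtain (2) from (P1) and (P4).

Suppose finally that $X_0$ is also a Fano zero locus. By (1), the sources and targets of the functors in \eqref{phi} are smooth and proper, and only finitely many are nonzero. Functors between their split-closed envelopes are then the same as perfect bimodules \cite{toen,tv}. Perfect bimodules are split-generated by Yoneda bimodules, which lie in the image of $\Phi$ by (P3). This proves the second statement of (3).
\end{proof}

\section{Conventions on twisted complexes} \label{conv}

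We say that a collection of objects \emph{split-generates} an object if the latter can be obtained from them by shifts, cones and direct summands. A Hochschild cohomology class acts on twisted complexes as a natural transformation of the identity. If the class is an idempotent $e$, we write $eK$ for the summand that it cuts out of $K$. The ring $QH^*(X)$ is finite-dimensional and supercommutative. So its unit is a finite sum of primitive idempotents $e$, and each even element has a single eigenvalue on $eQH^*(X)$.

\begin{lemma} \label{nilp} {\rm (Cones of nilpotent maps)}
If $\eps$ is a nilpotent endomorphism of $K$, then $\Cone(\eps)$ split-generates $K$.
\end{lemma}

\begin{proof}
By the octahedral axiom, $\Cone(\eps^N)$ is an iterated extension of shifts of $\Cone(\eps)$. If $\eps^N=0$, it has $K$ as a summand.
\end{proof}

\begin{definition} \label{ktype} {\rm (Complexes of Koszul type)}
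Let $R$ be a minimal, strictly unital, nonnegatively graded $A_\infty$ algebra with $R^0=\C$ and $R^1=0$. Let $\ell_1,\ldots,\ell_s\in R^2$. A twisted complex is \emph{of Koszul type} for these elements if it has the form $\Lambda(x_1,\ldots,x_s)\otimes R$ with $\deg x_j=1$, and its differential is
$$\sum_j\iota_j\otimes\ell_j+(\text{terms lowering the exterior degree by at least two}).$$
Here $\iota_jx_I=\pm x_{I\setminus j}$ if $j\in I$, and $\iota_jx_I=0$ otherwise.
\end{definition}

\begin{lemma} \label{rigid} {\rm (Rigidity)}
Suppose that $\ell_1,\ldots,\ell_s$ are linearly independent. Let $\phi$ be a closed morphism of degree zero between two complexes of Koszul type, with $\phi(1)\ne0$. Then $\phi$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
The component of $\phi$ from $\Lambda^p$ to $\Lambda^{p'}$ has coefficients in $R^{p-p'}$. So $\phi$ is the sum of a scalar matrix $\phi_0$ that preserves the exterior degree, and terms that lower it by at least two. Write $\iota_j$ and $\iota_j'$ for the operators of the source and the target. The part of the equation $\mu^1\phi=0$ that lowers the exterior degree by one is
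$$\sum_j(\iota_j'\phi_0\pm\phi_0\iota_j)\otimes\ell_j=0,$$
where the sign depends only on the exterior degree. By linear independence, $\iota_j'\phi_0=\mp\phi_0\iota_j$ for each $j$. For subsets $I,J$ of the same size, it follows that
$$\iota_J'\phi_0(x_I)=\pm\phi_0(\iota_Jx_I)=\pm\delta_{IJ}\,\phi_0(1).$$
Hence $\phi_0$ is diagonal with nonzero entries. Thus $\phi$ induces an isomorphism on the associated graded of the finite filtration by exterior degree, and is a quasi-isomorphism.
\end{proof}

\end{document}
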